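# Approximate Tree Decompositions of Arbitrary Graphs in Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

An algorithm that exploits small treewidth is only as fast as the step that finds its tree decomposition. For planar graphs with $n$ vertices and treewidth $k$, Kammer and Tholey obtained width $O(k)$ in a time linear in $n$ and polynomial in $k$. On general graphs, the known algorithms that guarantee a width polynomial in $k$ need a time superlinear in $n$ or exponential in $k$.

We show that $k^{O(1)}n$ time suffices on all graphs. Our randomized algorithm achieves width $O(k\sqrt{\log k})$, which matches the best bound known for unrestricted polynomial time. A deterministic variant achieves width $O(k\log k)$. On graphs with $m$ edges, we also obtain width $k^{O(1)}$ in expected time $O(n+m)$, where the previous bound on the width was $2^{O(k)}$. With an additive term $2^{k^{O(1)}}$ in the running time, the width drops to $4k+7$.

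## 1 Introduction

Treewidth, defined in Section 2, is normally used in two steps: one constructs a tree decomposition and then solves the actual problem on it. The second step often takes a time linear in the number $n$ of vertices, and its dependence on the treewidth $k$ can be mild. For instance, the determinant and the rank of a matrix can be computed with $O(k^3n)$ field operations from a decomposition of width $k$ [9]. In such cases the first step is the bottleneck. One would like it to be linear in $n$, polynomial in $k$, and as accurate as any polynomial-time algorithm. Kammer and Tholey [14] achieved this for planar graphs. We achieve it for all graphs.

**Recent results.** The best width known in polynomial time is $O(k\sqrt{\log k})$, due to Feige, Hajiaghayi and Lee [8], who improved the bound $O(k\log k)$ of Amir [1]. Bonnet [5] recently showed that every constant approximation ratio is NP-hard. Optimal decompositions can be found in time $2^{O(k^3)}n$ [3] or $2^{O(k^2)}n^4$ [16].

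The table lists the approximation algorithms whose running time is linear or almost linear in the size of the graph. For planar graphs, see also Gu and Xu [13].

| Reference | Width | Time |
|---|---|---|
| Kammer, Tholey [14] (planar graphs) | $O(k)$ | $O(nk^2\log k)$ |
| Bodlaender et al. [4] | $5k+4$ | $2^{O(k)}n$ |
| Korhonen [15] | $2k+1$ | $2^{O(k)}n$ |
| Fomin et al. [9] | $O(k^2)$ | $O(k^7n\log n)$ |
| Bernstein et al. [2] | $O(k\log^3 n)$ | $m^{1+o(1)}$ |
| Dong, Ye [7] | $O(k\log n)$ | $k^3m\log^{O(1)}n$ |
| Korhonen, Lokshtanov, Saurabh [17] | $2^{O(k)}$ | $O(n+m)$ |

To our knowledge, no algorithm for general graphs achieved any width polynomial in $k$ in $k^{O(1)}n$ time.

**Our results.** For an arbitrary graph of treewidth at most $k$, we obtain

- width $O(k\sqrt{\log k})$ in time $k^{O(1)}n$ by a randomized algorithm (Theorem 7.2),
- width $O(k\log k)$ in deterministic time $k^{O(1)}n$ (Theorem 7.3),
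- width $k^{O(1)}$ in expected time $O(n+m)$ (Theorem 7.4), and
- width $4k+7$, in the form of an elimination order, in expected time $O(n+m)+2^{k^{O(1)}}$ (Theorem 7.5).

Unless $\mathrm P=\mathrm{NP}$, the planar ratio $O(1)$ cannot be extended deterministically to all graphs in $k^{O(1)}n$ time [5]. Our results imply that every algorithm running in $k^{O(1)}n$ time on a given decomposition also runs in $k^{O(1)}n$ time without one. Theorems 7.2 and 7.3 extend to the weighted treewidth of [14].

## 2 Main Ideas

**Definition 2.1 (tree decomposition, bag, width).** A *tree decomposition* of a graph $G$ is a tree whose nodes carry vertex sets, called *bags*, with two properties. Every edge of $G$ has both ends in some bag, and the nodes whose bags contain a given vertex form a nonempty subtree. The *width* is the largest bag size minus one, and $\mathrm{tw}(G)$ is the smallest possible width. If the tree is rooted, the *top node* of a vertex is the highest node whose bag contains it.

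A *separation* of a graph $H$ is a pair $(L,R)$ with $L\cup R=V(H)$ and no edge between $L\setminus R$ and $R\setminus L$. Its *order* is $|L\cap R|$. It is *balanced* for a set $W$ if $|W\setminus L|\le\frac23|W|$ and $|W\setminus R|\le\frac23|W|$. We write $N(C)$ for the set of neighbors of $C$ outside $C$. The following facts are standard.

**Observation 2.2.**

(a) A minor of a graph of treewidth at most $k$ has treewidth at most $k$. Its vertices can be ordered so that each has at most $k$ later neighbors. In particular, it has at most $k$ times as many edges as vertices.

(b) If $\mathrm{tw}(H)\le k$, then for every $W\subseteq V(H)$ some separation of order at most $k+1$ is balanced for $W$.

(c) Suppose that, for every vertex $u$, each vertex of a set $\psi(u)$ shares a bag with $u$. Adding $\psi(u)$ to all bags that contain $u$ gives a tree decomposition again.

(d) Both ends of an edge lie in the bag of the deeper of their two top nodes.

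We use a RAM with words of $O(\log n)$ bits and assume $k\ge2$. By (a), we may reject graphs with more than $kn$ edges.

Our algorithm follows the top-down scheme of Robertson and Seymour [20]. It maintains a set $S$ of *placed* vertices such that every component $C$ of $G-S$ has a small neighborhood $W$. A *phase* finds a small set that splits $W$ evenly and places those of its vertices that lie in $C$. The difficulty is to run a phase without looking at all of $C$.

By the recursion of Bodlaender [3], we may assume that a coarse decomposition of width $k^{O(1)}$ is known. We arrange it into a hierarchy of *blocks* (Section 3). Bodlaender et al. [4] answer separator queries on such a hierarchy with tables of size exponential in $k$. We use *sketches* instead (Section 4). These are graphs with $k^{O(1)}$ vertices, obtained from the cut-covering theorem of Kratsch and Wahlström [18]. Combining cut-preserving graphs along a tree decomposition is known from mimicking networks [6]. Sketches preserve minimum separators exactly, so no error accumulates in the hierarchy, and any polynomial-time separator algorithm (Section 5) can be run on them.

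This gives a cost of $k^{O(1)}\log n$ per phase. We remove the logarithm by the order of the phases (Section 6). Each phase treats the component of an unplaced vertex that is highest in the hierarchy, and it places that vertex too. A phase on level $h$ then costs only $k^{O(1)}(h+1)$, and the number of phases decreases exponentially with $h$.

Finally, we distinguish two cases (Section 7). If $\log n$ is polynomial in $k$, logarithmic factors are free. Otherwise the graph is so large that we can tabulate the solutions of all subproblems with $k^{O(1)}$ vertices.

## 3 Decomposition into Blocks

In Sections 3 to 6, we are given a tree decomposition of $G$ with $O(n)$ nodes and bags of size at most $w$. By copying nodes, we make its tree subcubic. We assign every edge of $G$ to one node whose bag contains both ends.

**Definition 3.1 (cluster, block, boundary).** A *cluster* $x$ is a subtree that is left by at most three tree edges. Its *block* $G_x$ consists of the vertices in its bags and the edges assigned to its nodes. The *boundary* $\partial x$ is the set of vertices of $G_x$ that also occur in a bag outside $x$. The other vertices of $G_x$ are *inner* vertices.

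Thus $|\partial x|\le3w$, and all edges at an inner vertex belong to $G_x$. The next lemma is a version of Frederickson's topology trees [10].

**Lemma 3.2.** In $O(n)$ time we can construct a rooted binary tree of clusters, the *block tree*, with the following properties. Its leaves are the single nodes, its root is the whole tree, and every non-leaf cluster is the disjoint union of its two children. Every cluster has a *level* $h(x)$, which is $0$ at the leaves and increases strictly towards the root. There are $O((19/20)^hn)$ clusters of level $h$.

*Proof.* We proceed in rounds, starting with the single nodes. The $r\ge2$ current clusters form a subcubic tree, so more than $r/2$ of them have degree at most two. Hence at least $r/4$ edges of this tree have such an end. A maximal matching among these edges has at least $r/20$ edges, since each edge meets at most four others.

We merge the matched pairs. Each union is left by at most three edges, and its level is the number of the round. A round takes $O(r)$ time and reduces $r$ by a factor of at most $19/20$. ∎

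In particular,
$$\sum_x (h(x)+1)=O(n). \tag{1}$$

The *home* of a vertex $v$ is the lowest cluster of which $v$ is an inner vertex. The *portals* of $x$ are the vertices of $\partial x$ and the vertices with home $x$. The definitions give the following.

**Observation 3.3.**

(a) A vertex is an inner vertex exactly of its home and the ancestors of its home. The home of a vertex of $\partial x$ is a proper ancestor of $x$.

(b) If $x$ has children $y$ and $z$, then $G_x=G_y\cup G_z$ and $V(G_y)\cap V(G_z)\subseteq\partial y\cap\partial z$. The portals of $x$ are the vertices of $\partial y\cup\partial z$. In a leaf, every vertex is a portal.

(c) Each cluster is the home of at most $w$ vertices.

For (c), a vertex with a non-leaf home lies in both bags of the tree edge that joins the two children. All boundaries, homes and portals can be computed in $w^{O(1)}n$ time. Blocks are stored explicitly only at the leaves.

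## 4 Connection between Separators and Sketches

An *$(A,B)$-separator* of a graph $H$ is a vertex set that meets every path from $A$ to $B$. It may intersect $A$ and $B$, and it must contain $A\cap B$.

For $Z\subseteq V(H)$, the *torso* $H\langle Z\rangle$ has vertex set $Z$. Two of its vertices are adjacent if $H$ has a path between them with no internal vertex in $Z$. A torso of a torso of $H$ is a torso of $H$. Moreover:

**Observation 4.1.** Let $X\subseteq Z$. Two vertices of $Z\setminus X$ are connected in $H\langle Z\rangle-X$ if and only if they are connected in $H-X$.

We say that $Z$ *covers* a set $T$ of *terminals* if $T\subseteq Z$ and, for all $A,B\subseteq T$, the set $Z$ contains a minimum $(A,B)$-separator of $H$.

**Theorem 4.2 (Kratsch and Wahlström [18]).** Every set $T\subseteq V(H)$ is covered by a set of $O(|T|^3)$ vertices. A randomized polynomial-time algorithm finds such a set with failure probability $O(2^{-|V(H)|})$.

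**Definition 4.3 (sketch, reduction).** A *sketch* of $(H,T)$ is a torso $H\langle Z\rangle$, where $Z$ covers $T$ and satisfies the size bound of Theorem 4.2. A *reduction* is the computation of a sketch of an explicitly given pair $(H,T)$.

**Lemma 4.4.** Let $H=H_1\cup H_2$, and let $H_i'$ be a sketch of $(H_i,T_i)$ for $i=1,2$. Assume that $V(H_1)\cap V(H_2)\subseteq T_1\cap T_2$ and $T\subseteq T_1\cup T_2$. Then every sketch of $(H_1'\cup H_2',T)$ is a sketch of $(H,T)$.

*Proof.* Let $Z_i=V(H_i')$ and $Z=Z_1\cup Z_2$. A path of $H$ with no internal vertex in $Z$ lies in one of the graphs $H_i$. Hence $H_1'\cup H_2'=H\langle Z\rangle$.

We show that $Z$ covers $T$. Let $A,B\subseteq T$, and let $X$ be a minimum $(A,B)$-separator of $H$. Take a separation $(L,R)$ with $L\cap R=X$, $A\subseteq L$ and $B\subseteq R$. The set $X\cap V(H_1)$ is an $(L\cap T_1,R\cap T_1)$-separator of $H_1$. So $Z_1$ contains such a separator $X_1$ that is no larger, and $X_1$ contains $X\cap T_1$. Put $X'=X_1\cup(X\setminus V(H_1))$.

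Suppose that a path from $A$ to $B$ avoids $X'$. Cut it at all its vertices in $T_1\cup V(H_2)$. These include its two ends, and none of them lies in $X$. Each piece is either an edge of $H_2$ or a path of $H_1-X_1$ between two vertices of $T_1$. Neither kind of piece joins $L\setminus R$ to $R\setminus L$, a contradiction.

So $X'$ is a minimum $(A,B)$-separator whose vertices in $H_1$ lie in $Z_1$. The same replacement in $H_2$ gives one inside $Z$.

By Observation 4.1, the minimum $(A,B)$-separators of $H\langle Z\rangle$ are therefore minimum $(A,B)$-separators of $H$. The lemma follows. ∎

We compute a sketch of $(G_x,\partial x)$ for every cluster $x$, bottom-up with one reduction per cluster, and store it. Stored sketches are never changed. They allow us to add a few terminals quickly.

**Lemma 4.5.** Given a cluster $x$ and a set $U\subseteq V(G_x)$, a sketch of $(G_x,\partial x\cup U)$ can be computed with at most $|U|(h(x)+1)$ reductions on graphs with $(w+|U|)^{O(1)}$ vertices.

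*Proof.* For a cluster $y$ in the subtree of $x$, let $T_y=\partial y\cup(U\cap V(G_y))$. If no vertex of $U$ is an inner vertex of $y$, then $T_y=\partial y$ and we use the stored sketch.

By Observation 3.3(a), the remaining clusters lie on the paths from the homes of the vertices of $U$ up to $x$. Each path has at most $h(x)+1$ clusters. We treat them bottom-up, reducing a leaf directly and applying Lemma 4.4 at every other cluster. ∎

## 5 Computing Balanced Separators

**Definition 5.1 (splitter).** Let $\gamma<1$ and
$$b\ge\gamma b+s+1. \tag{2}$$
A *splitter* with parameters $(s,\gamma,b)$ receives a graph $H$ and a set $W$ of at most $b$ vertices. It either fails or returns a set $X$ with $|X|\le s$ such that every component of $H-X$ contains at most $\gamma|W|$ vertices of $W$. It must not fail if $H$ has a separation of order at most $k+1$ that is balanced for $W$.

We use three splitters. Exhaustive search has the parameters $(k+1,\frac23,3k+6)$. The second splitter comes from the following result.

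**Theorem 5.2 (Feige, Hajiaghayi and Lee [8]).** Suppose that $H$ has a separation of order at most $k+1$ that is balanced for $W$. Then one can find, in randomized polynomial time, a set $X$ of $O(k\sqrt{\log k})$ vertices such that every component of $H-X$ contains at most $\frac34|W|$ vertices of $W$.

This gives $s,b=O(k\sqrt{\log k})$. The output can be checked, so repetition makes the error probability exponentially small.

The third splitter is deterministic and fast on large graphs. It combines multiplicative weights [11] with region growing [12, 19]. We include the proof because we need the running time.

**Lemma 5.3.** There is a deterministic splitter with $s,b=O(k\log k)$ that runs in time $(|V(H)|+|E(H)|)(k\log|V(H)|)^{O(1)}$.

*Proof.* Let $t=|W|\ge1$ and $\nu=|V(H)|$. Give every vertex the length $\ell(v)=1$. Let $\Lambda$ be the current sum of all lengths, and put $\Delta=\Lambda/(10(k+1))$. The length of a path is the sum of the lengths of all its vertices. An ordered pair in $W\times W$ is *close* if it is joined by a path of length at most $\Delta$.

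While at least $\frac79t^2$ pairs are close, we perform a round. We choose a shortest path for every close pair and multiply each $\ell(v)$ by $1+a(v)/t^2$, where $a(v)$ counts the chosen paths through $v$. A round increases $\Lambda$ by at most $\Delta$.

Suppose that $(L,R)$ is balanced for $W$ and has order at most $k+1$. At most $\frac59t^2$ pairs lie within $L\setminus R$ or within $R\setminus L$. So in every round at least $\frac29t^2$ chosen paths meet $L\cap R$. Since $1+\xi\ge2^\xi$ on $[0,1]$, the product of the lengths in $L\cap R$ grows by a factor of at least $2^{2/9}$ per round. After $j$ rounds,
$$2^{2j/9}\le\Lambda^{k+1}\le\nu^{k+1}e^{j/10},$$
and hence $j\le20(k+1)\ln\nu$. We fail if there are more rounds.

Now fewer than $\frac79t^2$ pairs are close. While the remaining graph contains a vertex $u\in W$, let $d$ be the distance from $u$ in that graph, and define
$$X_r=\{v: d(v)-\ell(v)\le r<d(v)\},\qquad \mu(r)=\Lambda/t+\int_0^r|X_\rho|\,d\rho.$$
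We have $\mu(\Delta/2)\le(t+1)\mu(0)$. So some $r<\Delta/2$ satisfies $|X_r|\le 2\ln(t+1)\mu(r)/\Delta$, and it suffices to examine the intervals on which $X_r$ is constant. The set $X_r$ contains all outside neighbors of the ball $\{v:d(v)\le r\}$. We add $X_r$ to $X$ and delete it together with the ball. This deletes $u$.

The integral in $\mu(r)$ is at most the total length deleted, and there are at most $t$ iterations. Hence the values $\mu(r)$ sum to at most $2\Lambda$, and $|X|\le40(k+1)\ln(t+1)$.

A component of $H-X$ that meets $W$ lies in one ball, so all its pairs of vertices of $W$ are close. It therefore contains fewer than $\sqrt{7/9}\,t<0.9t$ vertices of $W$.

With $\gamma=0.9$ and $s=40(k+1)\ln(b+1)$, condition (2) holds for some $b=O(k\log k)$. The algorithm makes $(k\log\nu)^{O(1)}$ shortest-path computations on numbers with $(k\log\nu)^{O(1)}$ bits. ∎

## 6 Improving a Tree Decomposition

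Fix a splitter with parameters $(s,\gamma,b)$. Starting with $S=\emptyset$, we maintain the invariant

> **(I)** Every component of $G-S$ has at most $b$ neighbors.

**Algorithm.** Go through the vertices by non-increasing level of their homes. If the current vertex $v$, with home $x$, is not yet in $S$, run the following phase.

**Step 1:** Determine $W=N(C)$, where $C$ is the component of $G-S$ that contains $v$.

**Step 2:** Compute a sketch $H$ of $(G_x,\partial x\cup W\cup\{v\})$ by Lemma 4.5.

**Step 3:** Apply the splitter to $(H,W)$. If it fails, report that $\mathrm{tw}(G)>k$. Otherwise let $X$ be its output, and let $Y$ consist of $v$ and the vertices of $X$ in the component of $H-W$ that contains $v$.

**Step 4:** Add $Y$ to $S$. Create a node with bag $W\cup Y$. Its parent is the node of the last phase that placed a vertex of $W$. If $W=\emptyset$, attach it to any earlier node, if there is one.

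**Lemma 6.1.** The algorithm either correctly reports that $\mathrm{tw}(G)>k$ or returns a tree decomposition of width at most $b+s$ with at most $n$ nodes.

*Proof.* By Observation 3.3(a), all vertices of $\partial x$ are placed before the phase starts. So $C$ consists of inner vertices of $x$, and $G_x$ contains $W$ and all edges at $C$. Thus $C$ is a component of $G_x-W$. Observation 4.1 now gives $Y=(X\cap C)\cup\{v\}$.

Suppose that $\mathrm{tw}(G)\le k$. Then $G_x$ has a separation $(L,R)$ of order at most $k+1$ that is balanced for $W$. The sketch contains a $(W\cap L,W\cap R)$-separator $X^*$ of size at most $k+1$. Put the components of $H-X^*$ that meet $W\cap L$ on one side, and all others on the other side. This separation of $H$ is balanced for $W$, so the splitter does not fail.

We next check (I). Let $C'$ be a component of $C-Y$. It avoids $X$, and its neighbors lie in $W\cup X\cup\{v\}$. Its neighbors in $W\setminus X$ all belong to the component of $G_x-X$ that contains $C'$. By Observation 4.1 there are at most $\gamma|W|$ of them. Hence $|N(C')|\le\gamma b+s+1\le b$.

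It remains to verify the decomposition. When the later end of an edge is placed, the other end lies in $W\cup Y$, so every edge is in a bag.

Now consider a phase with $W\ne\emptyset$ and its parent phase, with sets $C_0$, $W_0$ and $Y_0$. Right after the parent phase, all of $W$ is placed, so $C$ is already a component of $G-S$. It has a neighbor in $Y_0$, and therefore $C\subseteq C_0$. This gives $W\subseteq W_0\cup Y_0$. Consequently, the nodes containing a vertex form a subtree below the phase that placed it. Every bag has at most $b+s+1$ vertices. ∎

**Lemma 6.2.** The algorithm can be implemented with $(w+b)^{O(1)}n$ time, $(w+b)^{O(1)}n$ reductions and at most $n$ calls of the splitter. All reductions and calls are on graphs with $(w+b)^{O(1)}$ vertices.

*Proof.* By Observation 3.3(c), a cluster $x$ is the home in at most $w$ phases. By Lemma 4.5, Steps 2 to 4 of such a phase need $(w+b)^{O(1)}(h(x)+1)$ time and reductions. Summing with (1) gives the claimed bound.

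For Step 1, we store a *summary* at every cluster $y$. It lists the components of $G_y-S$ that contain a portal of $y$. Each is represented by its portals and its neighbors in $G_y$. By (I), a component has at most $b$ such neighbors, so a summary has size $(w+b)^{O(1)}$. Since $v$ is a portal of $x$, the summary of $x$ contains $W$.

The summary of a leaf is computed directly. For any other cluster, Observation 3.3(b) shows that each listed component is a union of components listed at the children, glued at common boundary vertices. So a summary can be recomputed from those of the children in $(w+b)^{O(1)}$ time.

After a phase with home $x$, the proper ancestors of $x$ are never used again. Among the other clusters, only those whose blocks meet $Y$ change. They form a subtree rooted at $x$, and we recompute them bottom-up. Such a cluster either has a portal in $Y$, or lies on the path from the home of a vertex of $Y$ up to $x$.

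There are at most $(s+1)(h(x)+1)$ clusters of the second kind, and (1) applies again. To find those of the first kind, every vertex keeps a list of the clusters of which it is a portal. These lists have total length $O(wn)$, and each is used once. ∎

## 7 The Main Algorithm

The coarse decomposition comes from a smaller graph. The next lemma is a variant of Bodlaender's reduction step [3]. Its parameter $p$ will later let us avoid a factor of $k$ in the running time. Put $d=2k(k+1)$.

**Lemma 7.1.** Let $\mathrm{tw}(G)\le k$, let $q$ be a positive integer, and let $p\le1$ be a power of two. In expected time $O(n+m+pkm)$, one can compute a minor $G'$ of $G$ with at most $3dn/(pq)$ vertices in expectation. Every tree decomposition of $G'$ with bags of size at most $w_0\ge1$ can be lifted to one of $G$ with bags of size at most $2k(d+1)qw_0$. For $p=1$ the algorithm is deterministic.

*Proof.* Repeatedly start a search at an unused vertex, within the unused vertices, and stop when it has collected $q$ vertices or an entire component. This partitions $V(G)$ into connected *parts* in linear time. A part is *full* if it has $q$ vertices and *light* otherwise. No two light parts are adjacent.

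Contract every part and remove parallel edges. Let $F$ be the set of full vertices of the resulting minor $G^*$, so $|F|\le n/q$. By Observation 2.2(a), at most $|F|$ light vertices have degree at least $2k$. We call the other light vertices *low*.

Let $\Gamma$ be the graph on $F$ in which two vertices are adjacent if they have a common low neighbor. In an optimal decomposition of $G^*$, add the neighbors of each low vertex to all bags containing it. By Observation 2.2(c), this shows that $\mathrm{tw}(\Gamma)<d$. In particular, $\Gamma$ has at most $d|F|$ edges.

We do not construct $\Gamma$. Instead, we sample every low vertex independently with probability $p$. Let $\Gamma_0\subseteq\Gamma$ consist of $F$ and the edges produced by sampled vertices. For each such edge, mark one sampled common neighbor as *kept*. With radix sort, this takes expected time $O(n+pkm)$.

Order $F$ so that every $f\in F$ has at most $d$ later neighbors in $\Gamma_0$. Let $\psi(f)$ consist of $f$ and these neighbors. A low vertex $u$ that is not kept is *redundant* if it is isolated, or if $N(u)\subseteq\psi(f)$ for its first neighbor $f$. After grouping the low vertices by their first neighbor, we can test this in $O(n+m+|E(\Gamma_0)|)$ total time. We obtain $G'$ from $G^*$ by deleting the redundant vertices.

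A low vertex that is neither kept nor redundant is a common neighbor of the ends of an edge in $E(\Gamma)\setminus E(\Gamma_0)$. An edge of $\Gamma$ whose ends have $t$ common low neighbors is missed with probability $(1-p)^t$. It therefore accounts for at most $t(1-p)^t\le1/p$ such vertices in expectation. So the expected number of vertices of $G'$ is at most $|F|(2+d+d/p)\le3dn/(pq)$.

To lift a decomposition of $G'$, we enlarge its bags twice, using Observation 2.2(c). We first add $N(u)$ to all bags that contain a kept vertex $u$. The ends of every edge of $\Gamma_0$ then share a bag, so we can next add $\psi(f)$ to all bags that contain $f$. The bags now have size at most $2k(d+1)w_0$.

We then replace every vertex by its part. Finally, for each redundant part $D$, we add a leaf with bag $D\cup N_G(D)$. It is attached to a node whose bag contained the first neighbor of $D$ before the second enlargement, or anywhere if $D$ has no neighbor. This bag has at most $2kq$ vertices. ∎

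Our main algorithm applies Lemma 7.1 with $p=1$ and $q=6d$. It reports $\mathrm{tw}(G)>k$ if the ordering of $F$ does not exist or if $G'$ has more than $n/2$ vertices. Otherwise it decomposes $G'$ recursively, lifts the result, and improves it by the algorithm of Section 6. The recursion ends at the empty graph.

Since $G'$ is a minor of $G$, a report for $G'$ is also valid for $G$. All our splitters have $s,b=k^{O(1)}$, so every lifted decomposition has $w=k^{O(1)}$. The number of vertices halves in each recursive call. By Lemma 6.2, the whole algorithm therefore needs $k^{O(1)}n$ time, reductions and splitter calls, where the last two are on graphs with $k^{O(1)}$ vertices. We implement them in three ways.

**Variant A (tables).** We use the exhaustive splitter and perform reductions by exhaustive search, which succeeds by Theorem 4.2. After renumbering its vertices, an instance is a string of $k^{O(1)}$ bits. We store the answers in a binary trie, so each of the $2^{k^{O(1)}}$ possible instances is solved at most once. The total time is $k^{O(1)}n+2^{k^c}$ for a constant $c$, and the width is at most $b+s=4k+7$.

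If $n\ge2^{k^c}$, this time is $k^{O(1)}n$. The next two variants treat the remaining case $\log_2 n<k^c$.

**Variant B (randomization).** We use Theorems 4.2 and 5.2. By padding with isolated vertices and by repetition, respectively, we make the total error probability at most $1/n$. Each call still takes $k^{O(1)}$ time, since $\log_2 n<k^c$. An erroneous reduction still returns a torso, so it can only cause a wrong report, never an invalid decomposition.

**Variant C (no sketches).** We take $H=G_x$ in Step 2 and use Lemma 5.3. The block tree has depth $O(\log n)$, so all blocks together have size $k^{O(1)}n\log n$. Each block is used in at most $w$ phases. The total time is $(k\log n)^{O(1)}n=k^{O(1)}n$.

This proves the following two theorems.

**Theorem 7.2.** Given an $n$-vertex graph $G$ and an integer $k\ge2$, a randomized algorithm running in time $k^{O(1)}n$ either returns a tree decomposition of width $O(k\sqrt{\log k})$ or reports that $\mathrm{tw}(G)>k$. It makes a wrong report with probability at most $1/n$.

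**Theorem 7.3.** Given an $n$-vertex graph $G$ and an integer $k\ge2$, a deterministic algorithm either correctly reports that $\mathrm{tw}(G)>k$ or returns a tree decomposition

(a) of width $O(k\log k)$ in time $k^{O(1)}n$, or, alternatively,

(b) of width $4k+7$ in time $k^{O(1)}n+2^{k^{O(1)}}$.

If $k$ is not known, we try $k=2,4,8,\dots$, which preserves the time bounds and increases the width by a constant factor at most.

Both theorems extend to the weighted treewidth of [14], in which a bag is measured by the sum of its positive integer vertex weights. We may assume that all weights are at most $k+1$. Replace each vertex by a clique whose size is its weight, and join the cliques of adjacent vertices completely. The new graph has at most $(k+1)n$ vertices and treewidth at most the weighted treewidth. From a decomposition of it, we keep a vertex in exactly those bags that contain its entire clique. This gives a decomposition of $G$, because every clique of a graph lies in some bag.

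We next remove the dependence on $k$ from the running time.

**Theorem 7.4.** Given an integer $k\ge2$ and a graph with $n$ vertices, $m$ edges and treewidth at most $k$, a tree decomposition of width $k^{O(1)}$ can be computed in expected time $O(n+m)$.

*Proof.* Apply Lemma 7.1 with $1/(2k)<p\le1/k$ and with $q$ a sufficiently large polynomial in $k$. If $q>n$, a single bag will do. Otherwise $G'$ has $O(dkn/q)$ vertices in expectation.

We decompose $G'$ by Theorem 7.3(a) and perform the two enlargements of the lifting. For large enough $q$, this takes $O(n)$ expected time. The bags now contain at most $w_1=k^{O(1)}$ parts, where $w_1$ does not depend on $q$.

Replacing the parts by their vertices at this point would produce too large an output, so we merge bags first. Make the tree binary, let $r=O(|V(G')|+1)$ be its number of nodes, and put $g=dkw_1$. Working bottom-up, delete at most $r/g$ tree edges so that the remaining subtrees have fewer than $2g$ nodes each. Merge each subtree into one node, and only then replace the parts by their vertices.

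Each deleted edge causes at most $w_1q$ repeated occurrences of vertices. The total size of the bags is therefore at most $n+rw_1q/g$, which is $O(n)$ in expectation. The leaves for the redundant parts have total size $O(n+m)$. Every bag has at most $2gw_1q=k^{O(1)}$ vertices. ∎

Writing down a decomposition of width $O(k)$ can take $\Omega(nk)$ time, so our last result uses a compact output. The *width* of a vertex order $v_1,\dots,v_n$ is the maximum, over all $i$, of the number of neighbors of the component of $G-\{v_1,\dots,v_{i-1}\}$ that contains $v_i$. The reverse of such an order is an elimination order of the same width. The order in which Section 6 places the vertices has width at most $b+s$.

**Theorem 7.5.** Given an integer $k\ge2$ and a graph with $n$ vertices, $m$ edges and treewidth at most $k$, a vertex order of width at most $4k+7$ can be computed in expected time $O(n+m)+2^{k^{O(1)}}$.

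*Proof.* By Theorem 7.3(b), we may assume that $\log n$ exceeds any fixed polynomial in $k$.

Take the decomposition of $G$ from the previous proof, but without merging subtrees. It has $O(n)$ nodes and bags of size at most $w=k^{O(1)}$. We do not write out its bags. We can list any one of them in $O(w)$ time, and we know all top nodes. Make the tree subcubic and run the rounds of Lemma 3.2, which look only at the tree.

Let $Q$ be a polynomial in $k$, to be fixed below. After $O(\log Q)$ rounds, there are $O(n/Q)$ clusters with $Q^{O(1)}$ nodes each. We make them the leaves of the block tree and count levels from there. A leaf block consists of its boundary and the vertices whose top nodes lie in it. We assign the edges by Observation 2.2(d). All leaf blocks are thus constructed in time $O(n+m)+w^{O(1)}n/Q$.

A leaf block has $k^{O(1)}$ vertices. Its adjacency matrix and a bit mask for a subset of its vertices therefore fit into one word, which can serve as an array index. We build these matrices within the same time bound and maintain the placed vertices of each leaf as a mask.

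In $2^{k^{O(1)}}$ time we tabulate the sketches of all possible leaf blocks for all terminal sets. We also tabulate their summaries for every boundary and every set of placed vertices, counting only boundary vertices as portals. An operation on a leaf then costs $w^{O(1)}$ time, independently of $Q$.

We now run Variant A of the algorithm of Section 6 for the vertices whose homes are not leaves. By the proof of Lemma 6.2, this takes $w^{O(1)}n/Q+2^{k^{O(1)}}$ time. The first term is $O(n)$ for a suitable $Q$.

Afterwards every component of $G-S$ consists of inner vertices of one leaf $x$. If we apply the exhaustive splitter to $G_x$ itself, the remaining phases in $x$ depend only on its matrix and its mask. One more table lookup per leaf gives the order in which these phases place the remaining vertices. ∎

## 8 Conclusion

On every graph, the best approximation ratio known for treewidth in polynomial time can be reached in a time linear in the number of vertices and polynomial in the treewidth. The reduction uses the separator algorithm as a black box. Any better polynomial-time approximation of balanced separators would therefore carry over to Theorem 7.2.

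The exponent of $k$ in Theorems 7.2 and 7.3 is large, and we have not optimized it. In particular, we do not reach the time $O(nk)$ that Kammer and Tholey asked for in the planar case, unless the width may be a larger polynomial or $k$ is small compared to $\log n$. It would be interesting to obtain width $k\log^{O(1)}k$ in $O(nk)$ time on all graphs. We also leave open whether Theorems 7.2 and 7.4 can be derandomized without loss.
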